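# Low Rank Tensor Completion without the Curse of Dimensionality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reconstruction of a tensor of order $d$ and mode size $n$ from a few of its entries. For independent uniform samples, the known efficient methods for general incoherent low rank tensors need about $n^{d/2}$ entries. We show that this barrier disappears for correlated random samples, which are still chosen in advance and independently of the tensor. For the HOSVD, tensor train (TT) and hierarchical Tucker (HT) formats, we give a gradient iteration that matches the best rank-$r$ error of an arbitrary tensor up to a small additive term. The number of entries is optimal in $n$ and $r$. For TT and HT, this number and the running time are polynomial in $d$. For the TT format we also prove a multiplicative bound: from $nr^2\operatorname{poly}(d/\varepsilon)$ entries, every tensor is completed in polynomial time to within $10d$ times its best rank-$r$ error, outside an $\varepsilon$-fraction of the entries. No incoherence, conditioning or noise model is assumed. Under incoherence the exceptional entries disappear. As a consequence, halfspaces and ordered branching programs are agnostically learnable in fully polynomial time from nonadaptive queries.

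## 1 Introduction and Motivation

An incoherent $n\times n$ matrix of rank $r$ can be recovered efficiently from about $nr\log^2 n$ random entries [Gr11], which is close to its number of parameters. One would like the same for tensors $\mathbf X\in\mathbb R^{n\times\cdots\times n}$ of order $d$. A tensor of rank $r$ has $O(dnr+r^d)$ parameters in the HOSVD format, $O(dnr^2)$ in the TT format, and $O(dnr+dr^3)$ in the HT format. The last two formats are used for functions of many variables. There $n^d$ is astronomically large, and point evaluations are usually the only available information.

Rauhut, Schneider and Stojanac [RSS17] proposed iterative hard thresholding for these three formats. They showed that nearly this number of subgaussian or randomized Fourier measurements yields a tensor restricted isometry property (TRIP). Their convergence theorem needs a condition on the iterates that cannot be checked, and they point out the lack of rigorous results for efficient recovery from a near optimal number of measurements. They treat tensor completion, that is, recovery from entries, only numerically. The TRIP cannot help there, because a sampling map annihilates the rank one tensor supported on any unobserved entry.

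Later work on completion falls into several groups.

For independent uniform samples, efficient methods for general incoherent tensors need about $n^{d/2}$ entries [BM16, XY19, CLX22]. Structured or adaptive sampling achieves linear dependence on $n$ for the Tucker and CP formats, under incoherence or nondegeneracy assumptions [KS13, Zh19, HIKW24].

For large $d$, the standard tool is TT cross approximation [OT10]. The error bounds in [Sa14, Q+22] assume pivots of maximal volume or involve condition numbers of the selected submatrices. The bounds for higher order principal component analysis [No19, HNP23] assume that the empirical subspaces are accurate, and their constants grow with the depth of the tree. Tractability from point values has been studied in detail for rank one [BDDG14, KR19].

In learning theory, exact tensor trains can be learned from adaptive queries [B+00]. Adaptive methods for low rank sequence models appear in [LM25, GLS25]. Finally, sketching methods [MWZ22, BV24, CDF26] have strong guarantees, but they use linear functionals that involve the whole tensor.

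We show that completion is tractable in high order, without adaptivity and without structural assumptions. Our sampling sets are drawn before any entry is seen. Each sampled position is uniformly distributed, but groups of positions share some coordinates. All norms below refer to the uniform probability measure on the entries.

Our first result (Theorem 1) holds in all three formats. For every tensor $\mathbf X$ we compute a low rank tensor $\widehat{\mathbf X}$ with
$$\|\mathbf X-\widehat{\mathbf X}\|_2\le\min_{\operatorname{rank}\mathbf Z\le r}\|\mathbf X-\mathbf Z\|_2+\varepsilon\|\mathbf X\|_\infty$$
in root mean square. This takes $O(d^3nr^2\varepsilon^{-4})$ entries for TT and $O(d^2nr\varepsilon^{-2}+d^4r^3\varepsilon^{-6})$ entries for HT. A gradient iteration gives a corresponding bound for every convex Lipschitz loss, in which $\|\mathbf X\|_\infty$ no longer appears.

Our second result (Theorem 2) has no additive term. From $nr^2\operatorname{poly}(d/\varepsilon)$ entries of an arbitrary tensor we obtain
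$$\|(\mathbf X-\widehat{\mathbf X})\mathbf 1_{\Gamma^c}\|_2\le 10d\min_{\operatorname{rank}_{\rm TT}\mathbf Z\le r}\|\mathbf X-\mathbf Z\|_2$$
in root mean square, where $\Gamma$ contains on average at most an $\varepsilon$-fraction of the positions. Some exceptional set is unavoidable, since an isolated spike cannot be found. For incoherent tensors with arbitrary noise we remove it (Theorem 3).

The guarantees hold for each fixed tensor, over the randomness of the sample. We have not optimized the powers of $d$ and $1/\varepsilon$. The correlation between the samples is essential: with independent samples, each of the three theorems would break the learning with errors (LWE) problem.

Several ingredients have precedents. The sweep in Section 3 has the leaves-to-root structure of [Gra10, No19]. Its analysis uses the column sampling argument of Frieze, Kannan and Vempala [FKV04]. It is also related to the prefix search of [KM93] and to the quantum learner for matrix product states in [B+25]. Enlarging subspaces by residual directions is used in [DS14], and gradient steps with approximate projections in [GKK08, HIS15]. Section 4 uses leave-one-out arguments with ridge leverage scores, as in [C+15, CMM17]. Its main new ingredient is a reweighting of the samples that depends on the entry being predicted. With it, both the error and the exceptional fraction grow additively from mode to mode.

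Section 2 recalls the formats. Sections 3, 4 and 5 prove the three theorems. Section 6 treats independent samples and the consequences for learning.

### 1.1 Notation

We write $[n]=\{1,\dots,n\}$ and regard tensors as functions on $[n]^d$. With $\nu$ the uniform probability measure, $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\nu)$ and $\|\cdot\|_q$ is the norm of $L^q(\nu)$. Thus $\|\mathbf X\|_2=n^{-d/2}\|\mathbf X\|_F$. The same normalization is used for functions of fewer variables.

For $t\subset[d]$, the $t$-matricization of $\mathbf X$ has entries $\mathbf X(p,z)$, where $p$ collects the coordinates in $t$ and $z$ the remaining ones. Its $L^2$ distance from the matrices of rank at most $r$ is $\sigma_t(\mathbf X)$. We write $x_{<k}=(x_1,\dots,x_{k-1})$, and similarly $x_{>k}$. The orthogonal projection onto a subspace $U$ is $P_U$. The letter $C$ denotes absolute constants.

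Sections 2 and 3 hold in a more general setting, which we use in Section 6. There $\nu=\nu_1\otimes\cdots\otimes\nu_d$ is any product probability measure, and low rank tensors belong to $V_1\otimes\cdots\otimes V_d$ for given spaces $V_i\subset L^2(\nu_i)$ of dimension at most $n$. For ordinary tensors, $V_i=\mathbb R^n$.

Running times count operations on real numbers. Sampling from $\nu_i$ and evaluating an orthonormal basis function of $V_i$ have unit cost.

## 2 Tensor formats and tensor rank

A dimension tree has root $[d]$ and leaves $\{1\},\dots,\{d\}$, and each interior node is the disjoint union of its sons. A format consists of such a tree and a set $T$ of *constrained* nodes.

- **HOSVD.** The sons of the root are the leaves, and $T$ is the set of leaves.
- **TT.** For $k\ge2$, the node $[k]$ has sons $[k-1]$ and $\{k\}$. Here $T=\{[1],\dots,[d-1]\}$.
- **HT.** The tree is binary, and $T$ contains every node except the root.

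In each case $|T|\le2d$. A tensor in $V_1\otimes\cdots\otimes V_d$ has *rank at most $r$* if its $t$-matricization has rank at most $r$ for all $t\in T$.

Truncation by singular value decompositions [DDV00, Os11, Gra10] gives a tensor $\mathcal H_r(\mathbf Y)$ of rank at most $r$ with
$$\|\mathcal H_r(\mathbf Y)\|_2\le\|\mathbf Y\|_2,\qquad \|\mathbf Y-\mathcal H_r(\mathbf Y)\|_2^2\le\sum_{t\in T}\sigma_t(\mathbf Y)^2. \tag{1}$$

A *nested family* assigns to each $t\in T$ a subspace $U_t\subset W_t$. Here $W_{\{i\}}=V_i$ for a leaf, and for an interior node
$$W_t=\bigotimes_{s\text{ son of }t}U_s.$$
For an unconstrained leaf we put $U_{\{i\}}=V_i$. We write $W=W_{[d]}$.

Suppose that $\dim U_t\le K$ for all $t\in T$. Then every tensor in $W$ has rank at most $K$. Moreover $\dim W_t\le L_t$, where $L_t=n$ for a leaf. For an interior node, $L_t$ is the product of one factor $K$ for each constrained son and one factor $n$ for each unconstrained son.

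We store an orthonormal basis of $U_t$ through its coefficients in the product basis of $W_t$. Orthonormalization and the evaluation of all basis functions at a point then take time polynomial in $d$ and $\max_tL_t$.

## 3 Analysis of a gradient iteration with sampled projections

Iterative hard thresholding alternates gradient steps with the truncation $\mathcal H_r$. We instead project the gradient onto a nested family that is built from samples. Fix a multiple $R$ of $r$ and a multiple $K$ of $R$.

Let $\mathbf G$ be bounded, let $t$ be a node, and let $(\varphi_\alpha)$ be an orthonormal basis of $W_t$. Draw one random assignment $z$ of the coordinates outside $t$, and $L_t$ random assignments $p_l$ of the coordinates in $t$. All draws are independent and follow the marginals of $\nu$. We call
$$c=\frac1{L_t}\sum_{l=1}^{L_t}\mathbf G(p_l,z)\sum_\alpha\varphi_\alpha(p_l)\,\varphi_\alpha\in W_t$$
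a *sampled column* at $t$. At the root, $z$ is empty.

Given $z$, the summands are independent, with mean $P_{W_t}\mathbf G(\cdot,z)$ and mean squared norm at most $\|\mathbf G\|_\infty^2\dim W_t$. Hence
$$\mathbb E[c\mid z]=P_{W_t}\mathbf G(\cdot,z),\qquad \mathbb E\big[\|c-\mathbb E[c\mid z]\|_2^2\,\big|\,z\big]\le\|\mathbf G\|_\infty^2,\qquad \mathbb E\big[\|c\|_2^2\,\big|\,z\big]\le2\|\mathbf G\|_\infty^2. \tag{2}$$

A *sweep* takes $\mathbf G$ and a nested family with $\dim U_t\le K-R$ for $t\in T$. It has two steps.

1. Visit the nodes $t\in T$, sons before fathers. Form $W_t$ from the updated spaces of the sons. Enlarge $U_t$ by the span of $R$ independent sampled columns at $t$.
2. Return the average $\mathcal S(\mathbf G)\in W$ of $R/r$ independent sampled columns at the root.

The family remains nested and all its spaces increase. The sampled positions depend neither on $\mathbf G$ nor on the family, so they can be drawn in advance. A sequence of $K/R$ sweeps uses $K\sum_{t\in T}L_t+(K/r)L_{[d]}$ positions. This is at most
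$$m(K)=\begin{cases}dnK+K^{d+1}/r&\text{for HOSVD},\\ dnK^2&\text{for TT},\\ dnK+dK^3&\text{for HT}.\end{cases}$$

Now let $\ell(s,y)$ be convex and $1$-Lipschitz in $s$, with a computable subgradient $\ell'(s,y)$. An example is $\ell(s,y)=|s-y|$. Put
$$\mathcal L(\mathbf Z)=\int\ell(\mathbf Z(x),\mathbf X(x))\,d\nu(x),$$
and assume that $\mathcal L(\mathbf 0)$ is finite. Start from $\mathbf X^0=\mathbf 0$ and $U_t=\{0\}$ for $t\in T$, and iterate
$$\mathbf G^j(x)=-\ell'(\mathbf X^j(x),\mathbf X(x)),\qquad \mathbf X^{j+1}=\mathbf X^j+\lambda\,\mathcal S(\mathbf G^j). \tag{3}$$
Each sweep starts from the family left by the previous one and uses fresh positions. An entry of $\mathbf G^j$ requires only the corresponding entry of $\mathbf X$.

**Theorem 1.** *Fix one of the three formats and $\varepsilon\in(0,1)$. Each of the following algorithms reads at most $m(K)$ entries at nonadaptive random positions, runs in time polynomial in $m(K)$, and returns a tensor $\widehat{\mathbf X}$ of rank at most $K$.*

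*(a) Let $K=R=r\lceil25d/\varepsilon^2\rceil$, and compute $\widehat{\mathbf X}=\mathcal S(\mathbf X)$ by one sweep from the zero family. For every bounded $\mathbf X$ and every $\mathbf Z$ of rank at most $r$,*
$$\big(\mathbb E\|\mathbf X-\widehat{\mathbf X}\|_2^2\big)^{1/2}\le\|\mathbf X-\mathbf Z\|_2+\varepsilon\|\mathbf X\|_\infty .$$

*(b) Given $B>0$, let $R=r\lceil16d/\varepsilon^2\rceil$, $J=\lceil8/\varepsilon^2\rceil$, $K=JR$ and $\lambda=B/\sqrt{2J}$. Let $\widehat{\mathbf X}$ be the average of the iterates $\mathbf X^0,\dots,\mathbf X^{J-1}$ of (3). For every $\mathbf X$ and every $\mathbf Z$ of rank at most $r$ with $\|\mathbf Z\|_2\le B$,*
$$\mathbb E\,\mathcal L(\widehat{\mathbf X})\le\mathcal L(\mathbf Z)+\varepsilon B .$$

**Remark 1.**

(a) For fixed $d\ge3$ and $\varepsilon$, the number of entries is $O(nr+r^d)$ for HOSVD, $O(nr^2)$ for TT, and $O(nr+r^3)$ for HT. These orders are optimal, even among adaptive algorithms with unlimited time. Indeed, let $r$ divide $n$, write $\bar x_i=x_i\bmod r$, and let $\mathbf C$ be an array of independent signs. The tensor $\mathbf C(x_1,\bar x_2)$ has rank at most $r$ in every format. So do $\mathbf C(\bar x_1,\dots,\bar x_d)$ for HOSVD, $\mathbf C(\bar x_1,x_2,\bar x_3)$ for TT, and $\mathbf C(\bar x_1,\bar x_2,\bar x_3)$ for HT. Each entry reveals one sign, and a constant fraction of the signs must be read.

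(b) An output of rank $r$ is obtained by applying $\mathcal H_r$ to $\widehat{\mathbf X}$. By (1), $\|\widehat{\mathbf X}-\mathcal H_r(\widehat{\mathbf X})\|_2\le\sqrt{2d}\,\|\widehat{\mathbf X}-\mathbf Z\|_2$. The bound in part (a) therefore grows by a factor of at most $1+2\sqrt{2d}$.

(c) For the absolute loss, part (b) gives $\mathbb E\|\mathbf X-\widehat{\mathbf X}\|_1\le\|\mathbf X-\mathbf Z\|_1+\varepsilon B$. No bound on the individual entries of either tensor is needed.

In [RSS17, Remark 1(d)] the authors look for a head approximation in the sense of [HIS15] whose constants do not deteriorate with $r$ and $n$. The next lemma is a substitute at increased rank. It says that the part of $\mathbf G$ lost in a sweep is almost orthogonal to any given low rank tensor.

**Lemma 1.** *Fix $\mathbf G$, an initial nested family, and a tensor $\mathbf Z$ of rank at most $r$. Perform a sweep and let $P=P_W$ for the updated family. There is a random variable $\xi\ge0$ such that*
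$$|\langle\mathbf G,(I-P)\mathbf Z\rangle|\le\xi\,\|(I-P)\mathbf Z\|_2,\qquad \mathbb E\xi^2\le\frac{4dr}{R}\|\mathbf G\|_\infty^2 .$$
*Given the updated family, $\mathcal S(\mathbf G)$ has mean $P\mathbf G$ and mean squared deviation at most $(r/R)\|\mathbf G\|_\infty^2$.*

*Proof.* The last assertion follows from (2) at the root.

For the first assertion, start with the space $V_1\otimes\cdots\otimes V_d$. When $t$ is visited, replace the tensor factor $W_t$ by the updated $U_t$. This produces a decreasing chain of subspaces that ends in $W$. At node $t$, the difference of the two consecutive projections is
$$D_t\otimes Q_t,\qquad D_t=P_{W_t}-P_{U_t}.$$
Here $Q_t$ is an orthogonal projection acting on the variables outside $t$, and it is determined before the samples at $t$ are used. These differences are mutually orthogonal projections. Since $\mathbf Z$ lies in the first space of the chain,
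$$(I-P)\mathbf Z=\sum_{t\in T}(D_t\otimes Q_t)\mathbf Z$$
is an orthogonal sum.

The $t$-matricization of $(I\otimes Q_t)\mathbf Z$ has rank at most $r$. Write this tensor as $\sum_a u_{t,a}\otimes v_{t,a}$, with at most $r$ terms and with the $v_{t,a}$ orthonormal. These functions are also determined before the samples at $t$ are used. Put $g_{t,a}=\mathbb E_z[\mathbf G(\cdot,z)v_{t,a}(z)]$. Then
$$\langle\mathbf G,(I-P)\mathbf Z\rangle=\sum_{t,a}\langle D_tg_{t,a},D_tu_{t,a}\rangle,\qquad \sum_{t,a}\|D_tu_{t,a}\|_2^2=\|(I-P)\mathbf Z\|_2^2 .$$
By the Cauchy–Schwarz inequality we may take $\xi^2=\sum_{t,a}\|D_tg_{t,a}\|_2^2$.

Condition on everything that precedes the visit to $t$. Let $c_1,\dots,c_R$ be the sampled columns at $t$, with outer coordinates $z_1,\dots,z_R$. The vector
$$\tilde g=\frac1R\sum_{j=1}^Rv_{t,a}(z_j)\,c_j$$
belongs to $U_t$. By (2), its summands are independent, have mean $P_{W_t}g_{t,a}$, and have mean squared norm at most $2\|\mathbf G\|_\infty^2$. The number $\|D_tg_{t,a}\|_2$ is the distance from $P_{W_t}g_{t,a}$ to $U_t$. Therefore
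$$\mathbb E\|D_tg_{t,a}\|_2^2\le\mathbb E\|P_{W_t}g_{t,a}-\tilde g\|_2^2\le\frac2R\|\mathbf G\|_\infty^2 .$$
There are at most $2dr$ pairs $(t,a)$, which proves the bound on $\mathbb E\xi^2$. ∎

*Proof of Theorem 1.* The statements on rank, samples and time follow from the construction.

(a) Apply Lemma 1 with $\mathbf G=\mathbf X$. Let $\eta=\|\mathbf X-\mathbf Z\|_2$ and $e=\|(I-P)\mathbf X\|_2$. Since $\|(I-P)\mathbf Z\|_2\le e+\eta$,
$$e^2=\langle(I-P)\mathbf X,\mathbf X-\mathbf Z\rangle+\langle\mathbf X,(I-P)\mathbf Z\rangle\le e\eta+\xi(e+\eta).$$
If $e>\eta$, the right side is at most $e(\eta+2\xi)$. Thus $e\le\eta+2\xi$ in all cases. Adding the error at the root gives
$$\big(\mathbb E\|\mathbf X-\widehat{\mathbf X}\|_2^2\big)^{1/2}\le\eta+\Big(4\sqrt{dr/R}+\sqrt{r/R}\Big)\|\mathbf X\|_\infty\le\eta+\varepsilon\|\mathbf X\|_\infty .$$

(b) Let $P_j$ be the projection produced by the sweep for $\mathbf G^j$. The spaces increase, so $P_j\mathbf X^j=\mathbf X^j$. By convexity,
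$$\mathcal L(\mathbf X^j)-\mathcal L(\mathbf Z)\le\langle\mathbf G^j,\mathbf Z-\mathbf X^j\rangle=\langle P_j\mathbf G^j,\mathbf Z-\mathbf X^j\rangle+\langle\mathbf G^j,(I-P_j)\mathbf Z\rangle .$$
We apply Lemma 1 conditionally on the earlier sweeps, using $\|\mathbf G^j\|_\infty\le1$. The second term has expectation at most $2B\sqrt{dr/R}$. The first term has the same expectation as
$$\langle\mathcal S(\mathbf G^j),\mathbf Z-\mathbf X^j\rangle=\frac{\|\mathbf Z-\mathbf X^j\|_2^2-\|\mathbf Z-\mathbf X^{j+1}\|_2^2}{2\lambda}+\frac\lambda2\|\mathcal S(\mathbf G^j)\|_2^2 .$$
Also $\mathbb E\|\mathcal S(\mathbf G^j)\|_2^2\le2$. Averaging over $j$ and using convexity once more, we obtain
$$\mathbb E\,\mathcal L(\widehat{\mathbf X})-\mathcal L(\mathbf Z)\le\frac{B^2}{2\lambda J}+\lambda+2B\sqrt{dr/R}\le\varepsilon B .\qquad∎$$

## 4 Completion with relative error

The cost in Theorem 1 grows polynomially with the inverse accuracy, even if $\mathbf X$ has exactly low rank. We now remove the additive term for the TT format. In this section and the next, $\nu$ is uniform on $[n]^d$. We write $\sigma_k=\sigma_{[k]}(\mathbf X)$ and $\kappa=\sqrt{1+1/d}$, so that $\kappa^d\le\sqrt e$.

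Draw independent uniform points $p^1,\dots,p^M$ and $z^1,\dots,z^N$ in $[n]^d$. We observe $\mathbf X$ on
$$\Omega=\big\{(p^a_{<k},\,i,\,z^b_{>k}):\ k\in[d],\ i\in[n],\ a\in[M],\ b\in[N]\big\}. \tag{4}$$
This is the sampling pattern of TT cross approximation with random pivots, and $|\Omega|\le dnMN$.

For a tensor $\mathbf Y$ and $x\in[n]^d$, define the array $\mathbf Y_k[x]\in\mathbb R^{n\times N}$ by
$$\mathbf Y_k[x](i,b)=\mathbf Y(x_{<k},i,z^b_{>k}).$$
It depends on $x$ only through $x_{<k}$. The arrays $\mathbf X_k[p^a]$ are observed. So is $\mathbf X_1[x]$, which does not depend on $x$.

Define $\mathcal R_k:\mathbb R^{n\times N}\to\mathbb R^N$ by $(\mathcal R_kv)(b)=v(z^b_k,b)$. Consecutive arrays are linked by
$$\mathcal R_k\mathbf Y_k[x]=\mathbf Y_{k-1}[x](x_{k-1},\cdot),\qquad k=2,\dots,d. \tag{5}$$

For a vector or array $w$ with entries in $[0,1]$, let $\bar w$ be the mean of its entries. For $v$ of the same shape, let $|v|_w^2$ be the mean of the entries of $wv^2$. We omit the subscript if $w\equiv1$. Finally, put
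$$F_k=\operatorname{span}\{\mathbf X_k[p^a]:a\in[M]\},\qquad \delta=\frac{\varepsilon}{8d}.$$

To predict the entry at $x$, we compute estimates $v_k$ of $\mathbf X_k[x]$. We also compute weights $\omega_k$, which record the components of $v_k$ that can be trusted. Start with $v_1=\mathbf X_1[x]$ and $\omega_1\equiv1$. For $k=2,\dots,d$, perform the following steps.

1. Set $u=v_{k-1}(x_{k-1},\cdot)$ and $w=\omega_{k-1}(x_{k-1},\cdot)$.
2. Let $v_k$ minimize $|\mathcal R_kv-u|_w$ over $v\in F_k$.
3. Let $\omega_k$ maximize $\bar\omega$, up to an additive error $\delta$, over all $\omega\in[0,1]^{n\times N}$ such that
$$|v|_\omega\le\kappa\,|\mathcal R_kv|_w\quad\text{for all }v\in F_k. \tag{6}$$

All choices follow fixed deterministic rules, so $v_k$ and $\omega_k$ depend on $x$ only through $x_{<k}$. The arrays in $F_d$ do not depend on $b$, and we set $\widehat{\mathbf X}(x)=v_d(x_d,1)$.

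**Theorem 2.** *Let $\varepsilon\in(0,1)$, $M=\lceil8dr/\varepsilon\rceil$ and $N=\lceil CMd^4\varepsilon^{-2}\log(2d/\varepsilon)\rceil$, so that*
$$|\Omega|=O\big(nr^2\,d^7\varepsilon^{-4}\log(2d/\varepsilon)\big).$$
*Each entry of $\widehat{\mathbf X}$ is computed from the entries on $\Omega$ in time polynomial in $d$, $n$, $r$ and $1/\varepsilon$. For every tensor $\mathbf X$ there is a random set $\Gamma\subset[n]^d$ with $\mathbb E\,\nu(\Gamma)\le\varepsilon$ and*
$$\big(\mathbb E\|(\mathbf X-\widehat{\mathbf X})\mathbf 1_{\Gamma^c}\|_2^2\big)^{1/2}\le10\sum_{k=1}^{d-1}\sigma_k\le10d\min_{\operatorname{rank}_{\rm TT}\mathbf Z\le r}\|\mathbf X-\mathbf Z\|_2 .$$

**Remark 2.**

(a) Every tensor of TT rank at most $r$ is recovered exactly on an expected fraction of at least $1-\varepsilon$ of its entries.

(b) The set $\Gamma$ cannot be omitted. A tensor with a single nonzero entry has rank one, and finding that entry requires a constant fraction of all positions.

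(c) The output is a procedure that evaluates any requested entry. Since the weights depend on $x$, the tensor $\widehat{\mathbf X}$ need not have low rank.

(d) Tensors of CP rank $r$ have TT rank at most $r$, and tensor rings of rank $r$ have TT rank at most $r^2$. The theorem therefore gives polynomial bounds for these models as well. We do not obtain a polynomial analogue for arbitrary HT trees.

The proof uses two lemmas. The first will show that $F_k$ approximates $\mathbf X_k[x]$ for most $x$.

**Lemma 2.** *Let $y_0,\dots,y_M$ be vectors in a Euclidean space. Let $\rho_j$ be the distance from $y_j$ to the span of the other vectors, and let*
$$\tau=\min_{\dim U\le r}\sum_j\operatorname{dist}(y_j,U)^2 .$$
*There is a rule, equivariant under permutations of the vectors, that marks at most $4r$ indices so that $\sum_{j\text{ unmarked}}\rho_j^2\le4\tau$.*

*Proof.* If $\tau=0$, mark the indices with $\rho_j>0$. The corresponding vectors are linearly independent, so there are at most $r$ of them.

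Otherwise, let $\mathbf H$ be the Gram matrix, put $\theta=\tau/r$, and let $h_j=(\mathbf H(\mathbf H+\theta\mathbf I)^{-1})_{jj}$. The eigenvalues of $\mathbf H$ after the $r$ largest sum to $\tau$. Hence $\sum_jh_j\le r+\tau/\theta=2r$. Mark the indices with $h_j>1/2$; there are at most $4r$. For every $j$,
$$\rho_j^2+\theta\le\min_{c:\,c_j=1}c^T(\mathbf H+\theta\mathbf I)c=\frac1{((\mathbf H+\theta\mathbf I)^{-1})_{jj}}=\frac\theta{1-h_j}.$$
Thus $\rho_j^2\le2\theta h_j$ for unmarked $j$. These terms sum to at most $4\theta r=4\tau$. ∎

The second lemma shows that (6) can be enforced with a small loss of weight. The subspace may be arbitrarily coherent. The conclusion holds for all incoming weights simultaneously, which matters because these weights depend on the sample.

**Lemma 3.** *Let $F\subset\mathbb R^{n\times N}$ have dimension at most $M$, and let $\gamma,\delta\in(0,1)$. Let $i_1,\dots,i_N$ be independent and uniform in $[n]$, and put $(\mathcal Rv)(b)=v(i_b,b)$. Suppose that*
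$$N\ge CM\gamma^{-2}\delta^{-2}\log(2/\delta).$$
*Then there is a random variable $\Delta\ge0$ with $\mathbb E\Delta\le\delta$ and the following property. For every $w\in[0,1]^N$ there exists $\omega\in[0,1]^{n\times N}$ such that*
$$\bar\omega\ge\bar w-\Delta,\qquad |v|_\omega^2\le(1+\gamma)|\mathcal Rv|_w^2\quad\text{for all }v\in F .$$

*Proof.* Let $\pi$ be the uniform measure on $[n]\times[N]$, and let $\hat\pi$ be the uniform measure on the $N$ points $(i_b,b)$. Then $\mathbb E\hat\pi=\pi$. Choose $\beta:[n]\times[N]\to\mathbb R^M$ whose coordinate functions span $F$. For a matrix $\mathbf Y\succeq0$, put $q_{\mathbf Y}=\beta^T\mathbf Y\beta$.

We first construct $\Delta$ such that
$$\pi\big(q_{\mathbf Y}\le(1+\gamma)\theta\big)\ge\hat\pi(q_{\mathbf Y}\le\theta)-\Delta\qquad\text{for all }\mathbf Y\succeq0,\ \theta\ge0. \tag{7}$$

Choose $s=O(\gamma^{-2}\log(2/\delta))$ so that $\chi_s^2/s$ lies in $[1-\gamma/3,1+\gamma/3]$ with probability at least $1-\delta/4$. Consider the sets
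$$\{\beta^T\mathbf A^T\mathbf A\beta\le\theta\},\qquad \mathbf A\in\mathbb R^{s\times M},\ \theta\in\mathbb R.$$
Membership of a given point is a quadratic inequality in $sM+1$ parameters. This class therefore has VC dimension $O(sM)$ [GJ95].

Let $\Delta_0$ be the supremum of $|\pi-\hat\pi|$ over the class. For $N$ independent points and a class of VC dimension $v$, the expected uniform deviation is $O(\sqrt{v/N})$ [Ve18, Section 8.3]. The proof, by symmetrization and chaining, does not need identical distributions. Our assumption on $N$ thus gives $\mathbb E\Delta_0\le\delta/2$. Put $\Delta=\Delta_0+\delta/2$.

Fix the sample and $\mathbf Y$. Let $\mathbf A=s^{-1/2}\boldsymbol\Xi\mathbf Y^{1/2}$, where $\boldsymbol\Xi$ is a standard Gaussian $s\times M$ matrix, and put $q'=\beta^T\mathbf A^T\mathbf A\beta$. At each point, the inequality $|q'-q_{\mathbf Y}|\le(\gamma/3)q_{\mathbf Y}$ fails with probability at most $\delta/4$. For some realization, the set $S$ where it fails therefore satisfies $\pi(S)+\hat\pi(S)\le\delta/2$. Since $(1+\gamma/3)/(1-\gamma/3)\le1+\gamma$,
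$$\begin{aligned}\hat\pi(q_{\mathbf Y}\le\theta)&\le\hat\pi\big(q'\le(1+\gamma/3)\theta\big)+\hat\pi(S)\\&\le\pi\big(q'\le(1+\gamma/3)\theta\big)+\Delta_0+\hat\pi(S)\\&\le\pi\big(q_{\mathbf Y}\le(1+\gamma)\theta\big)+\Delta .\end{aligned}$$
This proves (7).

Now fix $w$, viewed as a function on the support of $\hat\pi$, and put $\alpha=\bar w-\Delta$. If $\alpha\le0$, take $\omega=0$. Otherwise, for a given $\mathbf Y$, let $\omega$ have mean $\alpha$ and fill the points in increasing order of $q_{\mathbf Y}$. The layer cake formula and (7) give
$$\begin{aligned}\int\omega q_{\mathbf Y}\,d\pi&=(1+\gamma)\int_0^\infty\big(\alpha-\pi(q_{\mathbf Y}\le(1+\gamma)\theta)\big)_+\,d\theta\\&\le(1+\gamma)\int_0^\infty\big(\bar w-\hat\pi(q_{\mathbf Y}\le\theta)\big)_+\,d\theta\\&\le(1+\gamma)\int wq_{\mathbf Y}\,d\hat\pi .\end{aligned}$$

The difference of the two sides is affine in $\omega$ and linear in $\mathbf Y$. The sets $\{\omega\in[0,1]^{n\times N}:\bar\omega=\alpha\}$ and $\{\mathbf Y\succeq0:\operatorname{tr}\mathbf Y=1\}$ are compact and convex. By the minimax theorem, a single $\omega$ satisfies the inequality for all $\mathbf Y$. Taking $\mathbf Y$ of rank one proves the lemma. ∎

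*Proof of Theorem 2.* Let $x$ be uniform and independent of the sample. Expectations below include $x$.

**Approximation by $F_k$.** For $k\ge2$, write
$$\mathbf X_k[x]=v_k^*+\varrho_k,$$
where $v_k^*$ is the unweighted orthogonal projection onto $F_k$. Apply Lemma 2 to the arrays $\mathbf X_k[x],\mathbf X_k[p^1],\dots,\mathbf X_k[p^M]$. Let $A_k$ be the event that the first one is unmarked.

Let $\mathbf Y$ be a best approximation of $\mathbf X$ whose $[k-1]$-matricization has rank at most $r$. All arrays $\mathbf Y_k[\cdot]$ lie in one subspace of dimension at most $r$, and $\mathbb E|\mathbf X_k[x]-\mathbf Y_k[x]|^2=\sigma_{k-1}^2$. Hence $\mathbb E\tau\le(M+1)\sigma_{k-1}^2$. The $M+1$ arrays are exchangeable, so
$$\mathbb P(A_k^c)\le\frac{4r}{M+1},\qquad \mathbb E\big[\mathbf 1_{A_k}|\mathcal R_k\varrho_k|^2\big]=\mathbb E\big[\mathbf 1_{A_k}|\varrho_k|^2\big]\le4\sigma_{k-1}^2. \tag{8}$$
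The equality holds because $A_k$ and $\varrho_k$ do not depend on the coordinates $z^1_k,\dots,z^N_k$ that define $\mathcal R_k$.

**Propagation of the error.** Put $e_k=|v_k-\mathbf X_k[x]|_{\omega_k}$. With respect to the seminorm $|\cdot|_w$, the vector $\mathcal R_k(v_k-v_k^*)$ is an orthogonal projection of $u-\mathcal R_kv_k^*$ onto $\mathcal R_kF_k$. Together with (6), this gives
$$|v_k-v_k^*|_{\omega_k}\le\kappa|\mathcal R_k(v_k-v_k^*)|_w\le\kappa|u-\mathcal R_kv_k^*|_w .$$
Consequently,
$$e_k\le\kappa\,|u-\mathcal R_k\mathbf X_k[x]|_w+\kappa|\mathcal R_k\varrho_k|+|\varrho_k| . \tag{9}$$
By (5), the average of $|u-\mathcal R_k\mathbf X_k[x]|_w^2$ over $x_{k-1}$ is exactly $e_{k-1}^2$.

Let $\chi_k$ be the indicator of $A_2\cap\dots\cap A_k$, with $\chi_1=1$, and let $\Theta_k^2=\mathbb E[\chi_ke_k^2]$. The variable $\chi_{k-1}$ does not depend on $x_{k-1}$. Minkowski's inequality, (8) and (9) therefore yield
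$$\Theta_k\le\kappa\,(\Theta_{k-1}+4\sigma_{k-1}).$$
Since $\Theta_1=0$, we obtain
$$\Theta_d\le4\sqrt e\sum_{k=1}^{d-1}\sigma_k. \tag{10}$$

**Propagation of the weights.** The space $F_k$ is independent of $z_k^1,\dots,z_k^N$. We apply Lemma 3 conditionally on $F_k$, with $\gamma=1/d$. Step 3 then achieves $\bar\omega_k\ge\bar w-\Delta_k-\delta$, where $\mathbb E\Delta_k\le\delta$. The average of $\bar w$ over $x_{k-1}$ is $\bar\omega_{k-1}$. Hence $\mathbb E\bar\omega_d\ge1-2d\delta$.

Let $\zeta(x)\in[0,1]$ be the mean of $\omega_d(x_d,\cdot)$. Then $\mathbb E\zeta=\mathbb E\bar\omega_d$, and Markov's inequality gives $\mathbb P(\zeta<1/2)\le4d\delta=\varepsilon/2$.

Let $\Gamma$ be the set of $x$ with $\chi_d=0$ or $\zeta(x)<1/2$. By (8) and the choice of $M$, we have $\mathbb E\nu(\Gamma)\le\varepsilon$. The number $e_d^2$ is the average of $\zeta(x)(\widehat{\mathbf X}(x)-\mathbf X(x))^2$ over $x_d$. Therefore
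$$\mathbb E\|(\mathbf X-\widehat{\mathbf X})\mathbf 1_{\Gamma^c}\|_2^2\le2\Theta_d^2 .$$
The error bound follows from (10) and $4\sqrt{2e}<10$.

**Running time.** Step 2 is a least squares problem. In a basis of $F_k$, condition (6) has the form $\sum_j\omega_j\beta_j\beta_j^T\preceq\mathbf A$, with $nN$ terms and $\mathbf A\succeq0$.

If $\beta_j$ is outside the range of $\mathbf A$, then $\omega_j$ must vanish. On this range we change coordinates so that $\mathbf A=\mathbf I$. If now $\beta_j^T\beta_j>2/\delta$, feasibility forces $\omega_j<\delta/2$. Setting all such weights to zero lowers the optimum by at most $\delta/2$.

The remaining program has polynomially bounded data, and its feasible set contains a cube of side $\delta/(2nN)$. The ellipsoid method finds a feasible point within $\delta/2$ of the optimum in polynomial time, whatever the magnitudes of the entries of $\mathbf X$. ∎

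## 5 Incoherent tensors

Under the usual incoherence assumption, the sampling set (4) gives stable recovery of all entries, and the output is a tensor train. A tensor $\mathbf Z$ of TT rank at most $r$ is *$\mu$-incoherent* if
$$\|u\|_\infty^2\le\mu r\|u\|_2^2$$
for every $u$ in the row space or the column space of any of its $[k]$-matricizations, $1\le k<d$.

We replace the weights by a norm constraint. For $k=2,\dots,d$, let the linear map $\mathcal B_k:\mathbb R^N\to\mathbb R^{n\times N}$ solve
$$\min_{\mathcal B}\ \sum_{a=1}^M\big|\mathcal B\mathcal R_k\mathbf X_k[p^a]-\mathbf X_k[p^a]\big|^2\quad\text{subject to}\quad|\mathcal Bu|\le\kappa|u|\ \text{ for all }u. \tag{11}$$
This is a semidefinite program of polynomial size.

Put $v_1=\mathbf X_1[x]$ and $v_k=\mathcal B_k\big(v_{k-1}(x_{k-1},\cdot)\big)$. Let $\widehat{\mathbf X}(x)$ be the mean of $v_d(x_d,\cdot)$. These formulas are a TT representation of $\widehat{\mathbf X}$ with ranks at most $N$.

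**Theorem 3.** *Let $\mathbf X=\mathbf Z+\mathbf E$, where $\mathbf Z$ is $\mu$-incoherent of TT rank at most $r$ and $\mathbf E$ is arbitrary. Let $\varepsilon\in(0,1)$, $M=\lceil C\mu r\log(2dr/\varepsilon)\rceil$ and $N=d^2M$, so that*
$$|\Omega|=O\big(d^3\mu^2nr^2\log^2(2dr/\varepsilon)\big).$$
*There is an event $A$ of probability at least $1-\varepsilon$ such that*
$$\big(\mathbb E\big[\mathbf 1_A\|\widehat{\mathbf X}-\mathbf Z\|_F^2\big]\big)^{1/2}\le10d\,\|\mathbf E\|_F .$$
*In particular, if $\mathbf E=\mathbf 0$, then $\widehat{\mathbf X}=\mathbf Z$ with probability at least $1-\varepsilon$.*

Neither the number of entries nor the error bound involves the singular values of $\mathbf Z$.

*Proof.* We use the following consequence of the matrix Chernoff inequality [Tr12]. Suppose that a space of dimension at most $r$ satisfies $\|u\|_\infty^2\le\mu r\|u\|_2^2$. Then $O(\gamma^{-2}\mu r\log(2r/\varepsilon'))$ independent uniform points preserve all squared norms in this space up to factors $1\pm\gamma$, with probability at least $1-\varepsilon'$.

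By a union bound, there is an event $A$ of probability at least $1-\varepsilon$ on which the following hold for every $[k]$-matricization of $\mathbf Z$:

- the points $p^a_{\le k}$ preserve squared norms in the column space up to $1\pm1/2$;
- the points $z^b_{>k}$ preserve squared norms in the row space up to $1\pm1/(3d)$.

We work on $A$ and fix $k\ge2$. Let $u$ belong to the row space of the $[k-1]$-matricization, and put $v(i,b)=u(i,z^b_{>k})$. For $k<d$, each function $u(i,\cdot)$ belongs to the row space of the $[k]$-matricization. For $k=d$, we have $|v|=\|u\|_2$. In both cases
$$|v|^2\le\Big(1+\frac1{3d}\Big)\|u\|_2^2\le\frac{1+1/(3d)}{1-1/(3d)}\,|\mathcal R_kv|^2\le\kappa^2|\mathcal R_kv|^2 .$$
The map $\mathcal R_kv\mapsto v$ is thus well defined on these vectors. Extended by zero on their orthogonal complement, it is a feasible point $\mathcal B^*$ of (11). It satisfies $\mathcal B^*\mathcal R_k\mathbf Z_k[x]=\mathbf Z_k[x]$ for all $x$.

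Put $D_k[x]=\mathcal B_k\mathcal R_k\mathbf Z_k[x]-\mathbf Z_k[x]$. Let $\|\cdot\|_{\rm emp}$ denote the root mean square of $|\cdot|$ over $p^1,\dots,p^M$. Comparing $\mathcal B_k$ with $\mathcal B^*$ in (11) gives
$$\begin{aligned}\|D_k\|_{\rm emp}&\le\|\mathcal B^*\mathcal R_k\mathbf E_k-\mathbf E_k\|_{\rm emp}+\|\mathcal B_k\mathcal R_k\mathbf E_k-\mathbf E_k\|_{\rm emp}\\&\le2\kappa\big(\|\mathcal R_k\mathbf E_k\|_{\rm emp}+\|\mathbf E_k\|_{\rm emp}\big).\end{aligned}$$
Both norms in the last line have second moment $\|\mathbf E\|_2^2$.

As a function of $x_{<k}$, each component of $D_k[x]$ lies in the column space of the $[k-1]$-matricization of $\mathbf Z$. On $A$, the average of $|D_k[x]|^2$ over $x$ is therefore at most $2\|D_k\|_{\rm emp}^2$. For uniform $x$, it follows that
$$\big(\mathbb E[\mathbf 1_A|D_k[x]|^2]\big)^{1/2}\le4\sqrt2\,\kappa\|\mathbf E\|_2 .$$

By (5),
$$v_k-\mathbf Z_k[x]=\mathcal B_k\big((v_{k-1}-\mathbf Z_{k-1}[x])(x_{k-1},\cdot)\big)+D_k[x].$$
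Let $\Theta_k^2=\mathbb E[\mathbf 1_A|v_k-\mathbf Z_k[x]|^2]$. Then $\Theta_1\le\|\mathbf E\|_2$ and $\Theta_k\le\kappa(\Theta_{k-1}+4\sqrt2\|\mathbf E\|_2)$. Hence
$$\Theta_d\le4\sqrt{2e}\,d\,\|\mathbf E\|_2\le10d\,\|\mathbf E\|_2 .$$
Jensen's inequality gives $\mathbb E[\mathbf 1_A\|\widehat{\mathbf X}-\mathbf Z\|_2^2]\le\Theta_d^2$. Rescaling to the Frobenius norm completes the proof. ∎

## 6 Independent samples and consequences for learning

We first show that the correlated positions cannot be replaced by independent ones. Let $q$ be a prime of order $d^3$, and let $s\in\mathbb Z_q^d$ be uniform. The LWE assumption [Re09] concerns pairs
$$(x,\ s\cdot x+e\bmod q),$$
where $x\in\mathbb Z_q^d$ is uniform and $e$ is a rounded Gaussian of standard deviation $q/d^2$. It states that polynomially many such pairs cannot be distinguished from uniform pairs in polynomial time.

**Proposition 1.** *Under this assumption, no polynomial time algorithm attains the TT or HT guarantees of Theorem 1, or the guarantees of Theorem 2 or 3, from polynomially many independent uniform entries. This holds already for $r=2$.*

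*Proof.* Take $n=q$ and independent errors $e_x$. Put
$$\mathbf X(x)=\cos\big(2\pi(s\cdot x+e_x)/q\big),\qquad \mathbf Z(x)=\cos(2\pi\, s\cdot x/q).$$
By the addition formula, every matricization of $\mathbf Z$ has rank at most two, and $\mathbf Z$ is $1$-incoherent. Moreover $\mathbb E\|\mathbf X-\mathbf Z\|_2^2=O(d^{-4})$.

LWE pairs supply independent uniform entries of $\mathbf X$, except with the negligible probability that a position repeats. For a small constant $\varepsilon$ and large $d$, each of the guarantees predicts a fresh entry to within $1/10$ with probability at least $3/4$. If the pairs are uniform instead, any prediction has this accuracy with probability at most $\arccos(4/5)/\pi+o(1)<1/4$. This distinguishes the two cases. ∎

With correlated positions, Theorem 1(b) has consequences beyond tensor completion. A halfspace is a $\pm1$-valued function $\operatorname{sign}(a\cdot x-\theta)$. An ordered branching program of width $r$ reads $x_1,\dots,x_d$ in turn, has at most $r$ states after each step, and outputs a sign.

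**Corollary 1.** *Let $\nu$ be uniform on $\{\pm1\}^d$ or standard Gaussian on $\mathbb R^d$, and let $f$ be a $\pm1$-valued function. The following can be done with nonadaptive queries to $f$.*

*(a) In time $\operatorname{poly}(d,1/\varepsilon)$, one can compute a classifier $h$ with*
$$\mathbb E\,\nu(h\ne f)\le\inf_{g\text{ halfspace}}\nu(g\ne f)+\varepsilon .$$
*On the cube, the same holds for ordered branching programs of width $r$, in time $\operatorname{poly}(d,r,1/\varepsilon)$.*

*(b) Suppose that $f$ is the sign of a nowhere vanishing sum $\sum_jc_jg_j$, with halfspaces $g_j$ and integers $c_j$ satisfying $\sum_j|c_j|\le B$. In time $\operatorname{poly}(d,B,1/\varepsilon)$, one can compute $h$ with $\mathbb E\,\nu(h\ne f)\le\varepsilon$.*

For halfspaces, the best earlier bounds known to us are $d^{\operatorname{poly}(1/\varepsilon)}$ without queries [KKMS08] and $\operatorname{poly}(d)\,2^{\operatorname{poly}(1/\varepsilon)}$ with queries in the Gaussian case [D+24]. Part (b) covers depth-two majority circuits and intersections of polynomially many halfspaces. It extends Jackson's theorem on DNF formulas [Ja97]. The algorithm of [GKM12] handles arbitrary functions of halfspaces, in time exponential in their number. The approximation used below is a form of the monotonicity argument in [MZ13, GKM12].

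*Proof.* We use the TT format. We first show that every halfspace $g$ is within $\eta$ in $L^2(\nu)$ of a tensor of norm at most one and rank $O(d/\eta^2)$, with $n=O(d/\eta^2)$.

On the cube, let $V_i$ contain all functions of $x_i$. In the Gaussian case, let $V_i$ consist of the step functions on $n$ intervals of equal probability. Let $g_0$ be the projection of $g$ onto $V_1\otimes\cdots\otimes V_d$. On the cube, $g_0=g$. In the Gaussian case, $g$ is monotone along each coordinate line, so it is nonconstant on at most one interval. Thus $\|g-g_0\|_2^2\le d/n$.

In any matricization of $g$, the sets $\{z:g(p,z)=1\}$ form a chain under inclusion. Divide the rows into $r$ groups in which the measures of these sets differ by at most $1/r$. Replace each row by a representative of its group. This gives a matrix of rank at most $r$, with squared error at most $4/r$. Projecting it shows that $\sigma_t(g_0)^2\le4/r$. By (1), $\|g_0-\mathcal H_r(g_0)\|_2^2\le4d/r$ and $\|\mathcal H_r(g_0)\|_2\le1$. This proves the claim.

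(a) Apply Theorem 1(b) with the absolute loss and $B=1$, using the claim with $\eta=\varepsilon$. For every halfspace $g$,
$$\mathbb E\|f-\widehat{\mathbf X}\|_1\le2\nu(g\ne f)+2\varepsilon .$$
As in [KKMS08], let $h=\operatorname{sign}(\widehat{\mathbf X}-\theta)$ with $\theta$ uniform in $[-1,1]$. At each point, $h$ differs from $f$ with probability at most $|f-\widehat{\mathbf X}|/2$. This proves the bound. An ordered branching program of width $r$ already has TT rank at most $r$ and norm one, so the same argument applies to it.

(b) The sum has at most $B$ nonzero terms, and $f\sum_jc_jg_j\ge1$ everywhere. Approximate each $g_j$ with $\eta=\varepsilon/(2B)$. This gives a tensor $\mathbf Z$ of rank $\operatorname{poly}(d,B,1/\varepsilon)$ with $\|\mathbf Z\|_2\le B$. For the loss $\ell(s,y)=(1-sy)_+$ it satisfies $\mathcal L(\mathbf Z)\le\varepsilon/2$. Theorem 1(b), with accuracy $\varepsilon/(2B)$, yields $\mathbb E\mathcal L(\widehat{\mathbf X})\le\varepsilon$. The classifier $h=\operatorname{sign}\widehat{\mathbf X}$ satisfies $\nu(h\ne f)\le\mathcal L(\widehat{\mathbf X})$. ∎
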